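\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb}
\usepackage{enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}

\title[Conjugacy of free Bernoulli shifts]{A conjugacy classification of free
Bernoulli shifts obtained from trace-preserving flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a countably infinite group, and let $A$ be a von Neumann algebra
with separable predual and a faithful normal state. The free Bernoulli shift
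with base $A$ is the action of $G$ on the free product of copies of $A$ indexed
by $G$. We show that if the centralizer of the state is not $\C$, then the
shifts with bases $A$ and $A*L(\F_\infty)$ are conjugate. It follows that all
free Bernoulli shifts over $G$ with nontrivial amenable tracial bases are
conjugate. We also solve the conjugacy problem for arbitrary states on
finite-dimensional bases other than $\C$: two such shifts are conjugate if and
only if the eigenvalue ratios of the two states generate the same group.
\end{abstract}

\maketitle

\section{Introduction}

A Bernoulli shift is the action of a countable group $G$ on a product of copies
of a fixed object, called the base, by translation of the coordinates. The
conjugacy problem asks which bases give the same action. For products of
probability spaces and $G=\Z$, Ornstein showed that entropy is a complete
invariant (\cite{Orn}), and the entropy of the base remains an invariant for
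all sofic groups (\cite{Bowen}). For tensor products of matrix algebras, Connes
and St{\o}rmer used entropy to distinguish the shifts with tracial bases
$M_n(\C)$ (\cite{CS}). If we use the free product of von Neumann algebras
instead, we obtain the \emph{free Bernoulli shifts}.

Entropy is of no help with these. The free shift on $L(\F_\infty)$ has entropy
zero (\cite{Stormer}; see also \cite{BDS}), and as far as we know it has been
open whether the shifts over $\Z$ with bases $\C^2$, $\C^3$, $M_2(\C)$, and
$L(\Z)$ are conjugate. The underlying algebras are well understood through the
work of Dykema (\cite{D93}, \cite{D97}), Shlyakhtenko (\cite{Shl}), and
Hartglass and Nelson (\cite{HN}). Dykema and R\u{a}dulescu also showed that an
infinite free product of II$_1$ factors absorbs $L(\F_\infty)$ (\cite{DR}).
These isomorphisms do not take the shift into account. Indeed, the crossed
product of the shift over $\Z$ with base $L(\F_n)$ is $L(\F_{n+1})$, so a
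conjugacy between two of these shifts forces two free group factors to be
isomorphic.

An isomorphism of the free group factors was announced in 2026 by OpenAI
(\cite{OAI}), and this is the closest earlier work. We cite it from memory and
use none of its results, but we owe to it the general strategy as we recall it.
One moves a set of free generators slightly along a trace-preserving flow, in
such a way that a long word in them comes to approximate an additional
generator, and then passes to a limit. That theorem identifies the bases
$L(\F_r)$, $r>1$, with one another. Our problem concerns bases which are not
isomorphic, and it presents two further difficulties. The flow must commute
with $G$, so it must treat infinitely many additional generators at once, and
these interfere with each other. Moreover, a base such as $\C^2$ has very few
deformations. We handle both by cutting a semicircular generator into small
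corners and absorbing one corner at a time. The interference in a corner is
quadratic in its $2$-norm, and the errors from different corners are
orthogonal.

We obtain three results for every countably infinite group $G$. The first is
that a free Bernoulli shift is unchanged up to conjugacy when its base $A$ is
replaced by $A*L(\F_\infty)$, provided that the centralizer of the state on $A$
is not $\C$ (Theorem \ref{absorb}). From this we deduce that all nontrivial
amenable tracial bases give conjugate shifts (Theorem \ref{tracial}). Finally,
we classify the shifts with finite-dimensional bases, up to both conjugacy and
cocycle conjugacy, by the group generated by the eigenvalue ratios of the state
(Theorem \ref{main}). We do not treat finite groups or states with trivial
centralizer.

\section{Background}

\subsection{Free products}
By a \emph{base} we mean a von Neumann algebra $A$ with separable predual,
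together with a faithful normal state $\varphi$. We write
$\|a\|_2=\varphi(a^*a)^{1/2}$, and all distances are measured in this norm. On
bounded sets it induces the strong operator topology. The \emph{centralizer} is
the algebra of all $a$ such that $\varphi(ab)=\varphi(ba)$ for every $b\in A$.

We refer to \cite{VDN} for free products. An element is \emph{centered} if its
state is zero. Given a free family of algebras, a \emph{reduced word} is a
nonempty product of centered elements in which neighbors come from different
members of the family. Its \emph{type} is the corresponding sequence of
members. Reduced words are centered, and those of different types are
orthogonal. The modular group of a free product state restricts to the modular
group of each free factor.

If $b$ is free from $\{a,a'\}$, then $\varphi(aba')=\varphi(b)\varphi(aa')$. By
induction, if $A_1,\ldots,A_n$ are free, then
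\begin{equation}\label{iso}
a_1\otimes\cdots\otimes a_n\mapsto a_1\cdots a_n
\quad\text{is isometric on } L^2(A_1)\otimes\cdots\otimes L^2(A_n).
\end{equation}
If $\tau$ is a trace, $\{a,a'\}$ is free from $\{b,b'\}$, and one of $a,a'$ is
centered, then
\begin{equation}\label{four}
\tau(aba'b')=\tau(aa')\tau(b)\tau(b').
\end{equation}
Free centered self-adjoint elements $a_1,\ldots,a_L$ satisfy Voiculescu's
inequality (\cite{V86})
\begin{equation}\label{voi}
\Big\|\sum_l a_l\Big\|\leq\max_l\|a_l\|+2\Big(\sum_l\|a_l\|_2^2\Big)^{1/2}.
\end{equation}
A standard semicircular element $c$ is centered, has $\|c\|_2=1$ and $\|c\|=2$,
and satisfies
\begin{equation}\label{catalan}
\tau(c^{n+1})=\sum_{i+j=n-1}\tau(c^i)\tau(c^j)\qquad(n\geq0).
\end{equation}
A free family of $n\leq\infty$ such elements generates $L(\F_n)$.

\subsection{Free Bernoulli shifts}
Throughout the paper, $G$ is a countably infinite group with identity $e$.

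\begin{defn}
Let $(A,\varphi)$ be a base, and let $A^{*G}$ be the free product of copies
$A_g$ $(g\in G)$ of $A$. The \emph{free Bernoulli shift} with base $A$ is the
action $\sigma$ of $G$ on $A^{*G}$ given by $\sigma_g(a_h)=a_{gh}$, where $a_h$
is the copy of $a\in A$ in $A_h$.

Two actions $\sigma$ and $\sigma'$ of $G$ are \emph{conjugate} if there is a
$*$-isomorphism $\theta$ with $\theta\sigma_g\theta^{-1}=\sigma'_g$ for all $g$.
They are \emph{cocycle conjugate} if instead
$\theta\sigma_g\theta^{-1}=\operatorname{Ad}(u_g)\sigma'_g$ for unitaries
satisfying $u_{gh}=u_g\sigma'_g(u_h)$.
\end{defn}

We also write $\varphi$ for the free product state. Any reduced word is
orthogonal to all but finitely many translates of any other, so
$\sigma_g(a)\to\varphi(a)1$ weakly as $g\to\infty$ for every $a\in A^{*G}$.
Hence $\sigma$ is ergodic and $\varphi$ is its only invariant normal state. In
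particular, a conjugacy between free Bernoulli shifts preserves the states.

\subsection{Ratio groups}

\begin{defn}
Let $A=\bigoplus_iM_{n_i}(\C)$ be finite-dimensional, with a faithful state
$\varphi$. The \emph{ratio group} $R(A,\varphi)$ is the multiplicative subgroup
of $(0,\infty)$ generated by the numbers $\lambda/\mu$, where $\lambda$ and
$\mu$ are eigenvalues of the same block of the density matrix of $\varphi$.
\end{defn}

The ratio group is trivial exactly when $\varphi$ is a trace. For a nontrivial
countable subgroup $R$ of $(0,\infty)$, let $T_R$ be the almost periodic free
Araki--Woods factor of \cite{Shl}, with its free quasi-free state. It is of
type III. For $R=\{1\}$, let $T_R=L(\F_\infty)$ with its trace. The following
known results will be used only in the proofs of Theorems \ref{tracial} and
\ref{main}.

\begin{thm}\label{known}
The isomorphisms denoted by $\cong$ below preserve states.
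\begin{enumerate}[(i)]
\item \emph{(\cite{D93}, \cite{D94}, \cite{Rad})} If $A$ is an amenable tracial
base or an interpolated free group factor, then
$A*L(\F_\infty)\cong L(\F_\infty)$.
\item \emph{(\cite{Shl})} We have $T_R*L(\F_\infty)\cong T_R\cong T_R^{*G}$. If
$T_R$ and $T_{R'}$ are isomorphic as von Neumann algebras, then $R=R'$.
\item \emph{(\cite{HN}, \cite{D97})} If $(A,\varphi)$ is finite-dimensional and
$\varphi$ is not a trace, then
$(A,\varphi)*(M_N(\C),\tr)\cong T_{R(A,\varphi)}$ for all large $N$.
\end{enumerate}
\end{thm}

In (iii), the main theorem of \cite{HN} identifies the free product up to a
finite-dimensional summand, and the description of that summand in \cite{D97}
shows that it vanishes for large $N$.

\section{Our results}

Most of the work takes place over a two-dimensional base. Fix a faithful state
on $D=\C^2$ and a centered self-adjoint $x\in D$ with $\|x\|_2=1$. Then $x^2-1$
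is a multiple of $x$. Let
$$M_0=D^{*G}\subset P_0=(D*L(\Z))^{*G},$$
with trace $\tau$. Thus $P_0$ is generated by a free family consisting of copies
$x_g$ of $x$ and standard semicircular elements $c_g$. We write $c=c_e$.

Let $\cP$ be the unital algebra generated by all the $x_g$ and $c_g$. It is the
algebraic free product of the algebras $D_g$ and $\C[c_g]$. For $K\subset G$,
let $\cM_K$ be the unital algebra generated by $\{x_g:g\in K\}$, and let
$\cM=\cM_G$. By \eqref{four}, the spaces $\cM c_k\cM$ $(k\in G)$ are mutually
orthogonal, and each is identified isometrically with a subspace of
$L^2(M_0)\otimes L^2(M_0)$ by
\begin{equation}\label{coarse}
ac_ka'\longleftrightarrow a\otimes a'.
\end{equation}

Our first lemma provides derivations that preserve the trace. It rests on the
integration by parts formulas for a semicircular element and for Voiculescu's
liberation derivation (\cite{V99}).

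\begin{lem}\label{elementary}
Let $g,k\in G$ and $y,y'\in\cM_{G\setminus\{g\}}$. Let $\Delta$ be the
derivation of $\cP$ such that
$$\Delta(x_g)=[x_g,[x_g,yc_ky']],\qquad \Delta(c_k)=-2y'x_gy,$$
and $\Delta$ vanishes on the other generators. Then $\tau\circ\Delta=0$.
\end{lem}

\begin{proof}
The derivation is well defined because it is given by a commutator on $D_g$. In
this proof we write $x$ for $x_g$ and $s$ for $c_k$, and we put $\eta=2y'xy$,
which is centered. Let $\cQ$ be the unital algebra generated by all generators
other than $s$, and let $\cR$ be the one generated by all generators other than
$s$ and $x$. We first claim that
\begin{equation}\label{parts}
\tau(\Delta(q)s)=\tau(q\eta)\qquad(q\in\cQ).
\end{equation}

The algebra $\cQ$ is spanned by words $q=r_0xr_1\cdots xr_n$, where $n\geq0$,
$r_i\in\cR$, and $r_1,\ldots,r_{n-1}$ are centered. Such words with different
values of $n$ are orthogonal, so those with $n\geq1$ are centered. Write
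$q=L_ixR_i$, displaying the $i$th occurrence of $x$. By \eqref{four},
\begin{multline*}
\tau(\Delta(q)s)=\sum_{i=1}^n\Big(\tau(L_ix^2y)\tau(y'R_i)
-2\tau(L_ixy)\tau(y'xR_i)\\
+\tau(L_iy)\tau(y'x^2R_i)\Big).
\end{multline*}
Here $\tau(L_ixy)=\tau(y'xR_i)=0$. Since $x^2-1$ is a multiple of $x$, the sum
equals $2\sum_i\tau(L_iy)\tau(y'R_i)$. The first factor vanishes unless $i=1$,
and the second vanishes unless $i=n$. So the sum is $2\tau(r_0y)\tau(y'r_1)$ if
$n=1$ and is zero otherwise. By \eqref{four} and orthogonality, the same is
true of $\tau(q\eta)$. This proves \eqref{parts}.

The functional $\tau\circ\Delta$ vanishes on commutators. By cyclic reduction,
$\cP$ is spanned modulo commutators by three kinds of elements:
\begin{enumerate}[(a)]
\item elements $q\in\cQ$;
\item products $bq$, where $b\in\C[s]$ is centered and $q\in\cQ$;
\item products $b_1q_1\cdots b_nq_n$, where $n\geq2$ and all $b_i\in\C[s]$ and
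$q_i\in\cQ$ are centered.
\end{enumerate}
In case (a), $\Delta(q)$ is a sum of terms $q'sq''$, which are centered. In
case (b), \eqref{four} and \eqref{parts} give
$$\tau(b\Delta(q))=\tau(bs)\tau(\Delta(q)s)=\tau(bs)\tau(q\eta).$$
On the other hand, $\Delta(s^n)=-\sum_{i+j=n-1}s^i\eta s^j$, so \eqref{four} and
\eqref{catalan} give $\tau(\Delta(b)q)=-\tau(bs)\tau(q\eta)$. The two terms
cancel.

In case (c), we apply the Leibniz rule and rotate the differentiated letter to
the front. The element $\Delta(b_i)$ lies in the span of $\C[s]\,\cQ\,\C[s]$,
and it is followed by a reduced word of length at least three which begins and
ends in $\cQ$. No reduced word of such a type occurs in the expansion of
$\Delta(b_i)$, so the trace is zero. The same argument, with $\cQ$ and $\C[s]$
interchanged, applies to $\Delta(q_i)$.
\end{proof}

\begin{defn}
Let $\cG$ be the set of trace-preserving automorphisms $\alpha$ of $P_0$ which
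commute with $\sigma$ and satisfy $\alpha(x_e)=Ux_eU^*$ for some unitary
$U\in P_0$. Let $\ell(\alpha)$ be the infimum of $\|U-1\|_2$ over all such $U$.

A $*$-derivation $\delta$ of $\cP$ is \emph{admissible} if it commutes with
$\sigma$, $\tau\circ\delta=0$, $\delta(c)\in\cM$, and $\delta(x_e)=[x_e,\xi]$ for
some skew-adjoint $\xi\in\cP$. We call $\xi$ a \emph{velocity} of $\delta$.
\end{defn}

{\bf Remark 1:} If $U$ and $V$ are unitaries as above for $\alpha$ and $\beta$,
then $\alpha(V)U$ is one for $\alpha\beta$. Hence $\cG$ is closed under
composition and $\ell(\alpha\beta)\leq\ell(\alpha)+\ell(\beta)$. We also have
$\|\alpha(x_g)-x_g\|_2\leq2\|x\|\ell(\alpha)$ for all $g$. Since $\alpha$ is
isometric and $\cM$ is dense in $L^2(M_0)$, it follows that for each fixed
$a\in M_0$,
$$\|\alpha(a)-a\|_2\to0\quad\text{as }\ell(\alpha)\to0.$$

The exponentiation of trace-preserving polynomial derivations goes back to
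Voiculescu (\cite{V02}). We need the following equivariant form.

\begin{lem}\label{flow}
Let $\delta$ be admissible with velocity $\xi$. There is a one-parameter group
$\{\alpha_t\}_{t\in\R}\subset\cG$ such that $\ell(\alpha_t)\leq|t|\,\|\xi\|_2$
and $\frac{d}{dt}\alpha_t(a)=\alpha_t(\delta(a))$ in norm for all $a\in\cP$.
\end{lem}

\begin{proof}
Represent $\xi$ by a formally skew-adjoint noncommutative polynomial $\Xi$ in
the $x_g$ and $c_g$, and $\delta(c)$ by a formally self-adjoint polynomial $H$
in the $x_g$. For $U\in P_0$ and self-adjoint $X\in P_0$, let $\Xi(U,X)$ and
$H(U)$ be their values under the substitutions $x_g\mapsto\sigma_g(Ux_eU^*)$ and
$c_g\mapsto\sigma_g(X)$. Consider the equation
\begin{equation}\label{ode}
U'=-\Xi(U,X)U,\qquad X'=H(U),\qquad U(0)=1,\quad X(0)=c.
\end{equation}
Its right side is a continuous polynomial map on a real Banach space, so it has
a unique local solution, which is real-analytic. Since $\Xi(U,X)$ is
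skew-adjoint, $U(t)$ is unitary. Therefore $X'$ is bounded, and the solution
exists for all $t\in\R$.

As $U(t)$ is unitary, the substitutions define a $*$-homomorphism
$\alpha_t:\cP\to P_0$ which commutes with $\sigma$. The identity
$\frac{d}{dt}\alpha_t=\alpha_t\circ\delta$ holds on generators by \eqref{ode},
and hence on $\cP$. For $a\in\cP$, the function $\tau(\alpha_t(a))$ is
real-analytic on $\R$, and its $n$th derivative at $0$ is $\tau(\delta^n(a))=0$
for every $n\geq1$. So $\alpha_t$ preserves the trace, and it extends to a
normal trace-preserving endomorphism of $P_0$ commuting with $\sigma$.

For fixed $s$, the pair $\big(\alpha_s(U(t))U(s),\alpha_s(X(t))\big)$ solves the
differential equation in \eqref{ode} with initial value $(U(s),X(s))$. By
uniqueness, $\alpha_s\alpha_t=\alpha_{s+t}$, so each $\alpha_t$ is an
automorphism. Finally, $\|U'(t)\|_2=\|\alpha_t(\xi)\|_2=\|\xi\|_2$.
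\end{proof}

We will build long words on subsets of $G$ whose translates have little
overlap.

\begin{lem}\label{sets}
Let $K\subset G$ be finite and $m,L\geq1$. There are disjoint sets
$F_1,\ldots,F_L\subset G\setminus K$, each with $m$ elements and with union $F$,
such that:
\begin{enumerate}[(i)]
\item each $k\neq e$ equals $gh^{-1}$ for at most two pairs
$(g,h)\in F\times F$;
\item if $g\in F_l$ and $h\in F_{l'}$ with $l\neq l'$, then
$(K\cup F_l)\cap gh^{-1}(K\cup F_{l'})=\{g\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\Lambda_l=\{g^{-1}a:g\in F_l,\ a\in K\cup F_l,\ a\neq g\}$. Condition (ii)
holds if the sets $\Lambda_l$ are disjoint. We fill $F_1,F_2,\ldots$ in order,
one element at a time. Let $F'$ be the set of elements chosen so far. When
adding $g$ to $F_l$, we require that $g\notin K\cup F'$, that
$ga^{-1}\notin F'(F')^{-1}$ for $a\in F'$, and that
$$g^{-1}a,\ a^{-1}g\notin\Lambda_1\cup\cdots\cup\Lambda_{l-1}
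\qquad(a\in K\cup F').$$
These requirements exclude only finitely many $g$. The last one keeps the sets
$\Lambda_l$ disjoint. By the second, none of the new quotients $ga^{-1}$ and
$ag^{-1}$ has occurred before. Each occurs at most once in each of these two
forms, which gives (i).
\end{proof}

By a \emph{corner projection} we mean an operator on $L^2(P_0)$ of the form
$$\Pi(a)=\lambda(paq+qap),$$
where $p,q\in M_0$ are projections, and either $pq=0$ and $\lambda=1$, or $p=q$
and $\lambda=\frac12$. It is an orthogonal projection which preserves
self-adjointness. We put $d(\Pi)=\|\Pi c\|_2^2$, so that
$d(\Pi)\leq2\tau(p)\tau(q)$. For $\alpha\in\cG$ and $a\in P_0$, we have
\begin{equation}\label{commute}
\|\alpha(\Pi a)-\Pi\alpha(a)\|_2\leq
2\|a\|\big(\|\alpha(p)-p\|_2+\|\alpha(q)-q\|_2\big).
\end{equation}

The next proposition contains the main estimate. It produces derivations of
small velocity which nearly rotate $\Pi c$ into $\cM$. Note that $\Pi c$ has
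$2$-norm $d(\Pi)^{1/2}$, while the error is of order $d(\Pi)$. The computation
is of the kind used in free Malliavin calculus to compare a multiple integral
with a semicircular element (\cite{KNPS}).

\begin{prop}\label{estimate}
Let $\Pi$ be a corner projection. There are admissible derivations $\delta_n$
with velocities $\xi_n$ such that the elements $z_n=-\delta_n(c)\in\cM$ satisfy
$\|z_n\|\leq6$ and
$$\|\xi_n\|_2\to0,\qquad\|z_n-\Pi z_n\|_2\to0,\qquad
\limsup_n\|\delta_n(z_n)-\Pi c\|_2\leq6\|x\|^2d(\Pi).$$
\end{prop}

\begin{proof}
Let $\epsilon>0$. By Kaplansky's density theorem, there are a finite set
$K\subset G$ and self-adjoint contractions $f,f'\in\cM_K$ with
$\|f-p\|_2\leq\epsilon$ and $\|f'-q\|_2\leq\epsilon$. Put
$B(a)=\lambda(faf'+f'af)$. The map $B$ has norm at most $2$ for both the
operator norm and the $2$-norm, and
\begin{equation}\label{approx}
\|B(a)-\Pi(a)\|_2\leq4\epsilon\|a\|\qquad(a\in P_0).
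\end{equation}

Let $m\geq2$ and $L\geq1$, and take $F_1,\ldots,F_L$ from Lemma \ref{sets}.
Below, $C_m$ denotes constants that depend only on $m$ and $\|x\|$. Let $W_l$ be
the product of the elements $x_g$ $(g\in F_l)$ in some fixed order, and put
$$w=\frac1{\sqrt{2L}}\sum_{l=1}^L(W_l+W_l^*),\qquad z=B(w).$$
By \eqref{voi}, $\|w\|\leq2+2\|x\|^m/\sqrt{2L}$. We take $L$ so large that
$\|w\|\leq3$. Then
\begin{equation}\label{z}
\|z\|\leq6,\qquad\|z-\Pi z\|_2=\|(1-\Pi)(B-\Pi)w\|_2\leq12\epsilon.
\end{equation}

For $g\in F_l$, write $W_l=u_gx_gv_g$, where $u_g$ and $v_g$ are the products of
the letters before and after $x_g$. Both have $2$-norm one by \eqref{iso}.
Define linear maps of $\cP$ by
$$S_g(a)=[x_g,\ v_gau_g+u_g^*av_g^*],\qquad
T_g(a)=u_g[x_g,a]v_g+v_g^*[x_g,a]u_g^*.$$
Put $\gamma=(2m\sqrt{2L})^{-1}$, and let $\delta^0$ be the derivation with
$$\delta^0(x_g)=\gamma[x_g,S_g(Bc)]\quad(g\in F),\qquad\delta^0(c)=-z,$$
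which vanishes on the other generators. It is a $*$-derivation because
$S_g(Bc)$ is skew-adjoint.

We claim that $\tau\circ\delta^0=0$. For $g\in F_l$, add the four derivations of
Lemma \ref{elementary} with $k=e$ and with $(y,y')$ equal to
$$(v_gf,\,f'u_g),\quad(v_gf',\,fu_g),\quad(u_g^*f,\,f'v_g^*),\quad
(u_g^*f',\,fv_g^*),$$
and multiply by $\lambda$. The result sends $x_g$ to $[x_g,S_g(Bc)]$ and $c$ to
$-2B(W_l+W_l^*)$. Summing over $g\in F$ and multiplying by $\gamma$, we obtain
$\delta^0$, which proves the claim.

Now let $\delta=\sum_{k\in G}\sigma_k\delta^0\sigma_k^{-1}$. On each element of
$\cP$, only finitely many terms are nonzero. The derivation $\delta$ is
admissible, with $\delta(c)=-z$ and velocity
$$\xi=\gamma\sum_{h\in F}\sigma_{h^{-1}}(S_h(Bc)).$$
The terms of this sum lie in the orthogonal spaces $\cM c_{h^{-1}}\cM$. Since
$F\cap K=\emptyset$, it follows from \eqref{iso} and \eqref{coarse} that
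$v_h(Bc)u_h$ and its adjoint have $2$-norm $\|Bc\|_2\leq2$. Hence
$\|S_h(Bc)\|_2\leq8\|x\|$, and
\begin{equation}\label{slow}
\|\xi\|_2^2\leq\gamma^2\cdot mL\cdot64\|x\|^2=\frac{8\|x\|^2}{m}.
\end{equation}

It remains to estimate $\delta(z)$. Since $\delta(x_g)=[x_g,\sigma_g(\xi)]$ and
$\|w\|\leq3$, the Leibniz rule and \eqref{slow} give
\begin{equation}\label{leibniz}
\|\delta(z)-B\delta(w)\|_2\leq6\big(\|\delta(f)\|_2+\|\delta(f')\|_2\big)
\leq\frac{C'}{\sqrt m},
\end{equation}
where $C'$ depends only on $f$, $f'$, and $x$. They also give
\begin{equation}\label{sum}
B\delta(w)=\frac1{4mL}\sum_{g,h\in F}Y_{g,h},\qquad
Y_{g,h}=BT_g\sigma_{gh^{-1}}S_h(Bc)\in\cM c_{gh^{-1}}\cM.
\end{equation}

First consider the terms with $g=h$. Let $a\otimes a'\in\cM\otimes\cM$ act on
$\cP$ by $b\mapsto aba'$. For $g\in F_l$, the map $T_gS_g$ is given in this way
by an element $\omega_g\in\cM_{F_l}\otimes\cM_{F_l}$, which is a sum of four
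terms. The term $b\mapsto u_g[x_g,[x_g,u_g^*bv_g^*]]v_g$ corresponds to
$$u_gx_g^2u_g^*\otimes v_g^*v_g-2u_gx_gu_g^*\otimes v_g^*x_gv_g
+u_gu_g^*\otimes v_g^*x_g^2v_g,$$
on which $\tau\otimes\tau$ takes the value $2$. The same holds for the term
$b\mapsto v_g^*[x_g,[x_g,v_gbu_g]]u_g^*$. On the other two terms
$\tau\otimes\tau$ vanishes, because $\tau(u_gv_g)=\tau(W_l)=0$. Thus
$\Omega_l=\frac1{4m}\sum_{g\in F_l}\omega_g$ satisfies
$(\tau\otimes\tau)(\Omega_l)=1$. The algebras $\cM_{F_l}$ are free, so the
elements $\Omega_l-1\otimes1$ are mutually orthogonal, and their $2$-norms are
at most $C_m$. Their average therefore has $2$-norm at most $C_m/\sqrt L$. By
\eqref{coarse}, applying an element $\omega\in\cM\otimes\cM$ to $Bc$ gives an
element of $2$-norm at most $2\|\omega\|_2$. We conclude that
\begin{equation}\label{diagonal}
\Big\|\frac1{4mL}\sum_{g\in F}Y_{g,g}-B^2c\Big\|_2\leq\frac{C_m}{\sqrt L}.
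\end{equation}

Next let $g\in F_l$ and $h\in F_{l'}$ with $l\neq l'$, and put $k=gh^{-1}$. Then
$Y_{g,h}$ is a sum of four terms of the form
\begin{equation}\label{term}
B\Big(u\,\big[x_g,[x_g,\ u'\sigma_k(Bc)v']\big]\,v\Big),
\end{equation}
where $u,v\in\cM_{F_l\setminus\{g\}}$ and $u',v'\in\cM_{kF_{l'}\setminus\{g\}}$
all have $2$-norm one. By Lemma \ref{sets}, the five sets
$$K,\qquad F_l\setminus\{g\},\qquad\{g\},\qquad kF_{l'}\setminus\{g\},\qquad kK$$
are disjoint, so the corresponding algebras are free. When \eqref{term} is
expanded, each side of $c_k$ carries one factor from each of these algebras, in
a fixed order. Applying \eqref{iso} in both tensor factors of \eqref{coarse}, we
find that \eqref{term} has $2$-norm
$$\|Bc\|_2\cdot\|x^2\otimes1-2x\otimes x+1\otimes x^2\|_2\cdot\|Bc\|_2
\leq4\|x\|^2\|Bc\|_2^2.$$
So $\|Y_{g,h}\|_2\leq16\|x\|^2\|Bc\|_2^2$. There are at most $m^2L$ remaining
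pairs, in which $g$ and $h$ lie in the same set $F_l$, and for these
$\|Y_{g,h}\|_2\leq C_m$. By Lemma \ref{sets}(i), at most two of the terms with
$g\neq h$ lie in any one of the orthogonal spaces $\cM c_k\cM$. Therefore
\begin{equation}\label{off}
\Big\|\frac1{4mL}\sum_{g\neq h}Y_{g,h}\Big\|_2^2
\leq\frac2{16m^2L^2}\sum_{g\neq h}\|Y_{g,h}\|_2^2
\leq32\|x\|^4\|Bc\|_2^4+\frac{C_m}L.
\end{equation}

By \eqref{approx}, $\|Bc-\Pi c\|_2\leq8\epsilon$ and
$\|B^2c-\Pi c\|_2\leq24\epsilon$. Combining this with
\eqref{leibniz}, \eqref{sum}, \eqref{diagonal}, and \eqref{off}, we get
$$\|\delta(z)-\Pi c\|_2\leq6\|x\|^2\big(d(\Pi)^{1/2}+8\epsilon\big)^2
+24\epsilon+\frac{C'}{\sqrt m}+\frac{C_m}{\sqrt L}.$$
To define $\delta_n$, take $\epsilon=1/n$ and choose $f$ and $f'$. Then choose
$m\geq n$ with $C'/\sqrt m\leq1/n$, and finally $L$ with $\|w\|\leq3$ and
$C_m/\sqrt L\leq1/n$. The proposition follows from the last inequality,
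\eqref{z}, and \eqref{slow}.
\end{proof}

Running the corresponding flows for a quarter turn moves one corner of $c$
close to $M_0$ and leaves the rest of $c$ nearly fixed.

\begin{lem}\label{turn}
Let $\Pi$ be a corner projection. There are $\alpha_n\in\cG$ such that
$\ell(\alpha_n)\to0$, $\|(1-\Pi)(\alpha_n(c)-c)\|_2\to0$, and
$$\limsup_n\dist(\Pi\alpha_n(c),M_0)\leq10\|x\|^2d(\Pi).$$
\end{lem}

\begin{proof}
Let $\alpha_{n,t}$ be the flow of the derivation $\delta_n$ of Proposition
\ref{estimate}, and put $X_n(t)=\alpha_{n,t}(c)$ and $Y_n(t)=\alpha_{n,t}(z_n)$.
All limits below are uniform for $0\leq t\leq\pi/2$. By Lemma \ref{flow},
$\ell(\alpha_{n,t})\to0$. Since $\|z_n\|\leq6$, Remark 1 and \eqref{commute}
give
$$\|(1-\Pi)Y_n\|_2\to0,\qquad\|\alpha_{n,t}(\Pi c)-\Pi X_n\|_2\to0.$$
As $X_n'=-Y_n$, the first limit implies that $\|(1-\Pi)(X_n-c)\|_2\to0$.

Put $Z_n=\Pi X_n+iY_n$. Then
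$$Z_n'-iZ_n=(1-\Pi)Y_n+i\alpha_{n,t}\big(\delta_n(z_n)-\Pi c\big)
+i\big(\alpha_{n,t}(\Pi c)-\Pi X_n\big),$$
which has $2$-norm at most $6\|x\|^2d(\Pi)+o(1)$. Integrating the derivative of
$e^{-it}Z_n(t)$, we obtain
$$\|Z_n(\pi/2)-iZ_n(0)\|_2\leq3\pi\|x\|^2d(\Pi)+o(1).$$
The self-adjoint part of $Z_n(\pi/2)-iZ_n(0)$ is $\Pi X_n(\pi/2)+z_n$, and
$z_n\in M_0$. So we may take $\alpha_n=\alpha_{n,\pi/2}$.
\end{proof}

\begin{prop}\label{whole}
For every $\epsilon>0$, there is $\beta\in\cG$ with $\ell(\beta)<\epsilon$ and
$\dist(\beta(c),M_0)<\epsilon$.
\end{prop}

\begin{proof}
The algebra $M_0$ is diffuse. Otherwise it would have a matrix algebra as a
direct summand. The finitely many such summands of largest trace would be
permuted by $\sigma$, so by ergodicity they would add up to $M_0$, which is
infinite-dimensional.

Given $r\geq1$, we may therefore choose projections $p_1,\ldots,p_r\in M_0$ of
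trace $1/r$ with sum $1$. Let $\Pi_1,\ldots,\Pi_J$ be the corner projections of
the pairs $(p_i,p_{i'})$ with $i\leq i'$, and put $d_j=d(\Pi_j)$. These
projections are mutually orthogonal, add up to the identity, and commute with
the trace-preserving conditional expectation $E$ onto $M_0$. We have
$\sum_jd_j=1$ and $d_j\leq2/r^2$.

Fix $\eta>0$. We show by induction on $k=0,\ldots,J$ that there is $\beta\in\cG$
with $\ell(\beta)<\eta$ and
\begin{align}
\dist(\Pi_j\beta(c),M_0)&<10\|x\|^2d_j+\eta&&(j\leq k),\label{done}\\
\|\Pi_j(\beta(c)-c)\|_2&<\eta&&(j>k).\label{waiting}
\end{align}
For $k=0$, take the identity. Suppose $\beta$ works for some $k<J$, and let
$\alpha_n$ be given by Lemma \ref{turn} for $\Pi_{k+1}$. For $j\leq k$, the
element $a=E\Pi_j\beta(c)\in M_0$ does not depend on $n$. By Remark 1 and
\eqref{commute},
$$\|\Pi_j\alpha_n\beta(c)-a\|_2=\|\alpha_n(\Pi_j\beta(c)-a)\|_2+o(1)
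=\dist(\Pi_j\beta(c),M_0)+o(1).$$
For $j>k$, we have in the same way
$$\|\Pi_j\alpha_n\beta(c)-\Pi_j\alpha_n(c)\|_2
\to\|\Pi_j(\beta(c)-c)\|_2<\eta.$$
By Lemma \ref{turn}, this gives \eqref{done} for $j=k+1$ and \eqref{waiting} for
$j>k+1$, with $\alpha_n\beta$ in place of $\beta$ and $n$ large. Also
$\ell(\alpha_n\beta)<\eta$ for large $n$. This completes the induction.

For $k=J$, orthogonality gives
\begin{align*}
\dist(\beta(c),M_0)^2&=\sum_j\dist(\Pi_j\beta(c),M_0)^2\\
&\leq200\|x\|^4\sum_jd_j^2+2J\eta^2\leq\frac{400\|x\|^4}{r^2}+2J\eta^2.
\end{align*}
It remains to take $r$ large and then $\eta$ small.
\end{proof}

We now pass to a general base. This is possible because the automorphisms in
$\cG$ act on each $D_g$ by a unitary conjugation.

\begin{lem}\label{extend}
Let $(A,\varphi)$ be a base whose centralizer contains $D$ as a unital
subalgebra, with $\varphi$ restricting to the given state on $D$. Regard $P_0$
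as a subalgebra of $P=(A*L(\Z))^{*G}$. Let $\alpha\in\cG$, and let $U\in P_0$ be
a unitary with $\alpha(x_e)=Ux_eU^*$. Then $\alpha$ extends to a
state-preserving automorphism of $P$ which commutes with $\sigma$ and satisfies
$\alpha(a)=UaU^*$ for all $a\in A_e$.
\end{lem}

\begin{proof}
The algebra $P_0$ lies in the centralizer of $P$. Let $A^\circ$ be the kernel of
the $\varphi$-preserving conditional expectation of $A$ onto $D$. It is a
$D$-bimodule consisting of centered elements. We claim that
\begin{equation}\label{zero}
\varphi(b_0a_1b_1\cdots a_nb_n)=0
\end{equation}
whenever $n\geq1$, $a_i\in A^\circ_{g_i}$, $b_i\in P_0$, and $b_i$ is orthogonal
to $D_{g_i}$ for each $1\leq i<n$ with $g_i=g_{i+1}$.

By Kaplansky's theorem, we may assume that each $b_i$ lies in $\cP$. (To keep
the orthogonality, subtract from each approximant its expectation onto
$D_{g_i}$.) By linearity, we may then assume that $b_i$ is $1$ or a reduced
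word, and that $b_i\notin D_{g_i}$ when $g_i=g_{i+1}$. If the first letter of
$b_i$ lies in $D_{g_i}$, absorb it into $a_i$. If the last lies in
$D_{g_{i+1}}$, absorb it into $a_{i+1}$. The whole product becomes a reduced word
in the algebras $A_g$ and $\C[c_g]$, which proves \eqref{zero}.

Put $U_g=\sigma_g(U)$. We show that the algebras $U_gA_gU_g^*$ and
$\C[\alpha(c_g)]$ form a free family. Take an alternating product of centered
elements of these algebras. By linearity, we may assume that each letter from
$U_gA_gU_g^*$ is either $\alpha(x_g)$ or an element of $U_gA_g^\circ U_g^*$. If
no letter is of the second kind, the product is the image under $\alpha$ of a
reduced word, so it is centered. Otherwise it has the form
$$\alpha(b_0)\,U_{g_1}a_1U_{g_1}^*\,\alpha(b_1)\cdots
U_{g_n}a_nU_{g_n}^*\,\alpha(b_n),$$
where $a_i\in A^\circ_{g_i}$ and each $b_i$ is $1$ or a reduced word. If
$g_i=g_{i+1}=g$, then $b_i$ is a reduced word whose first letter is not in $D_g$,
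so $b_i$ is orthogonal to $D_g$. Hence $U_g^*\alpha(b_i)U_g$ is orthogonal to
$U_g^*\alpha(D_g)U_g=D_g$, and the product is centered by \eqref{zero}.

Conjugation by $U_g$ preserves $\varphi$. The free family just considered
generates a von Neumann algebra containing $\alpha(P_0)=P_0$, hence every $U_g$,
and hence all of $P$. The uniqueness of the free product now gives the required
automorphism. It commutes with $\sigma$ because it does so on generators.
\end{proof}

\begin{thm}\label{absorb}
Let $G$ be a countably infinite group, and let $(A,\varphi)$ be a base whose
centralizer is not $\C$. The free Bernoulli shifts over $G$ with bases $A$ and
$A*L(\F_\infty)$ are conjugate.
\end{thm}

\begin{proof}
A nontrivial projection in the centralizer of $A$ generates a copy of $D$, to
which the preceding results apply. Put
$$M=A^{*G},\qquad N_j=(A*L(\F_j))^{*G},\qquad N=(A*L(\F_\infty))^{*G},$$
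so that $M=N_0\subset N_1\subset\cdots\subset N$. In this proof, all
automorphisms preserve the state and commute with $\sigma$. Each automorphism of
$N_j$ extends to $N$ by acting trivially on the remaining free factors. We say
that an inclusion $Q\subset Q'$ among these algebras has property $(*)$ if, for
all finite sets $X\subset Q$ and $Y\subset Q'$ and all $\epsilon>0$, there is an
automorphism $\beta$ of $Q'$ such that
$$\|\beta(a)-a\|_2<\epsilon\quad(a\in X),\qquad
\dist(\beta(y),Q)<\epsilon\quad(y\in Y).$$

We first show that $M\subset N_1$ has $(*)$. By Proposition \ref{whole} and Lemma
\ref{extend}, there are automorphisms $\beta_n$ of $N_1$ which preserve $P_0$,
satisfy $\dist(\beta_n(c),M_0)\to0$, and act on $A_e$ by conjugation with
unitaries converging strongly to $1$. Then $\beta_n(a)\to a$ in $2$-norm for
every $a\in M$, and the same holds for $\beta_n^{-1}$. The self-adjoint elements
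$t_n=E\beta_n(c)\in M_0$ have norm at most $2$, and
$\beta_n^{-1}(\sigma_g(t_n))\to c_g$ strongly for each $g$. Let $y$ be a
polynomial in the $c_g$ and in elements of $M$, and let $y_n\in M$ be obtained
from it by replacing each $c_g$ with $\sigma_g(t_n)$. Multiplication is strongly
continuous on bounded sets, so $\beta_n^{-1}(y_n)\to y$ strongly. Hence
$\dist(\beta_n(y),M)\to0$. Such polynomials are dense in $L^2(N_1)$, which
proves $(*)$.

The same argument, applied to the base $A*L(\F_{j-1})$, shows that
$N_{j-1}\subset N_j$ has $(*)$ for every $j$. It follows that $M\subset N$ has
$(*)$. Indeed, we may approximate $Y$ by a finite subset of some $N_j$, move that
set close to a finite subset of $N_{j-1}$, and continue down to $M$. At each of
these $j$ steps we move $X$ as little as we like, and the errors add because
automorphisms are isometric.

Choose sequences $\{a_i\}\subset M$ and $\{y_i\}\subset N$ which are dense in
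$2$-norm, and let $\theta_0$ be the identity of $N$. We construct automorphisms
$\theta_n$ of $N$ and elements $b_{i,n}\in M$ $(i\leq n)$ such that
\begin{align}
\|\theta_n(b_{i,n})-y_i\|_2&<2^{-n}&&(i\leq n),\label{onto}\\
\|\theta_n(a)-\theta_{n-1}(a)\|_2&<2^{-n}&&(a\in X_n),\label{cauchy}
\end{align}
where $X_n=\{a_i:i\leq n\}\cup\{b_{i,k}:i\leq k<n\}$. To do so, apply $(*)$ to
$X_n$ and $\{\theta_{n-1}^{-1}(y_i):i\leq n\}$ with $\epsilon=2^{-n}$, and put
$\theta_n=\theta_{n-1}\beta^{-1}$.

By \eqref{cauchy} and density, the bounded sequence $\theta_n(a)$ is Cauchy in
$2$-norm for every $a\in M$. It therefore converges strongly to an element
$\theta(a)\in N$. The map $\theta$ is a state-preserving unital
$*$-homomorphism, so it is normal and injective, and it commutes with $\sigma$.
By \eqref{onto} and \eqref{cauchy}, $\|\theta(b_{i,n})-y_i\|_2\leq2^{1-n}$. Thus
$\theta(M)$ is dense in $L^2(N)$.

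Each $\theta_n$ commutes with the modular group of $N$, and this group leaves
$M$ invariant. So it leaves $\theta(M)$ invariant as well. By Takesaki's theorem
(\cite{Tak}), there is a state-preserving conditional expectation of $N$ onto
$\theta(M)$. It induces the identity on $L^2(N)$, so $\theta(M)=N$.
\end{proof}

Every tracial base is its own centralizer, so Theorems \ref{absorb} and
\ref{known}(i) yield the following:

\begin{thm}\label{tracial}
Let $G$ be a countably infinite group, and let $A\neq\C$ be an amenable tracial
base or an interpolated free group factor. The free Bernoulli shift over $G$
with base $A$ is conjugate to the one with base $L(\F_\infty)$. In particular,
any two such shifts are conjugate.
\end{thm}

{\bf Remark 2:} The crossed product $A^{*G}\rtimes G$ is the free product
$A*L(G)$. For bases $A$ and $B$ as in Theorem \ref{tracial}, we therefore obtain
an isomorphism $A*L(G)\to B*L(G)$ which fixes $L(G)$ pointwise and carries
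$A^{*G}$ onto $B^{*G}$. Taking $G=\Z$ and forgetting this extra structure
recovers the isomorphism of the free group factors announced in \cite{OAI}.

For states which are not traces, one invariant survives.

\begin{thm}\label{main}
Let $G$ be a countably infinite group, and let $(A,\varphi)$ and $(B,\psi)$ be
finite-dimensional bases other than $\C$. The following are equivalent:
\begin{enumerate}[(i)]
\item The free Bernoulli shifts over $G$ with bases $A$ and $B$ are conjugate.
\item These shifts are cocycle conjugate.
\item The von Neumann algebras $A^{*G}$ and $B^{*G}$ are isomorphic.
\item $R(A,\varphi)=R(B,\psi)$.
\end{enumerate}
\end{thm}

\begin{proof}
Put $R=R(A,\varphi)$. We claim that there is a state-preserving isomorphism
$A*L(\F_\infty)\cong T_R$. If $\varphi$ is a trace, this is Theorem
\ref{known}(i). Otherwise, the three parts of that theorem give, for large $N$,
$$A*L(\F_\infty)\cong A*M_N(\C)*L(\F_\infty)\cong T_R*L(\F_\infty)\cong T_R.$$
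The centralizer of $A$ contains every maximal abelian subalgebra which contains
the density matrix, so it is not $\C$. By Theorem \ref{absorb}, the shift with
base $A$ is conjugate to the shift with base $T_R$. The same holds for $B$ and
its ratio group, so (iv) implies (i).

By definition, (i) implies (ii) and (ii) implies (iii). Finally,
$A^{*G}\cong T_R^{*G}\cong T_R$, and likewise $B^{*G}\cong T_{R(B,\psi)}$. Hence
(iii) implies (iv) by Theorem \ref{known}(ii).
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bowen} L. Bowen, \emph{Measure conjugacy invariants for actions of
countable sofic groups}, J. Amer. Math. Soc. \textbf{23} (2010), 217--245.

\bibitem{BDS} N. Brown, K. Dykema, and D. Shlyakhtenko, \emph{Topological
entropy of free product automorphisms}, Acta Math. \textbf{189} (2002), 1--35.

\bibitem{CS} A. Connes and E. St{\o}rmer, \emph{Entropy for automorphisms of
II$_1$ von Neumann algebras}, Acta Math. \textbf{134} (1975), 289--306.

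\bibitem{D93} K. Dykema, \emph{Free products of hyperfinite von Neumann algebras
and free dimension}, Duke Math. J. \textbf{69} (1993), 97--119.

\bibitem{D94} K. Dykema, \emph{Interpolated free group factors}, Pacific J.
Math. \textbf{163} (1994), 123--135.

\bibitem{D97} K. Dykema, \emph{Free products of finite dimensional and other von
Neumann algebras with respect to non-tracial states}, Fields Inst. Commun.
\textbf{12} (1997), 41--88.

\bibitem{DR} K. Dykema and F. R\u{a}dulescu, \emph{Compressions of free products
of von Neumann algebras}, Math. Ann. \textbf{316} (2000), 61--82.

\bibitem{HN} M. Hartglass and B. Nelson, \emph{Free products of
finite-dimensional and other von Neumann algebras in terms of free Araki--Woods
factors}, Adv. Math. \textbf{382} (2021), 107656.

\bibitem{KNPS} T. Kemp, I. Nourdin, G. Peccati, and R. Speicher, \emph{Wigner
chaos and the fourth moment}, Ann. Probab. \textbf{40} (2012), 1577--1635.

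\bibitem{OAI} OpenAI, preprint on the isomorphism of the free group factors,
2026 (cited from memory).

\bibitem{Orn} D. Ornstein, \emph{Bernoulli shifts with the same entropy are
isomorphic}, Adv. Math. \textbf{4} (1970), 337--352.

\bibitem{Rad} F. R\u{a}dulescu, \emph{Random matrices, amalgamated free products
and subfactors of the von Neumann algebra of a free group, of noninteger index},
Invent. Math. \textbf{115} (1994), 347--389.

\bibitem{Shl} D. Shlyakhtenko, \emph{Free quasi-free states}, Pacific J. Math.
\textbf{177} (1997), 329--368.

\bibitem{Stormer} E. St{\o}rmer, \emph{Entropy of some automorphisms of the
II$_1$-factor of the free group in infinite number of generators}, Invent. Math.
\textbf{110} (1992), 63--73.

\bibitem{Tak} M. Takesaki, \emph{Conditional expectations in von Neumann
algebras}, J. Funct. Anal. \textbf{9} (1972), 306--321.

\bibitem{V86} D. Voiculescu, \emph{Addition of certain non-commuting random
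variables}, J. Funct. Anal. \textbf{66} (1986), 323--346.

\bibitem{V99} D. Voiculescu, \emph{The analogues of entropy and of Fisher's
information measure in free probability theory VI: Liberation and mutual free
information}, Adv. Math. \textbf{146} (1999), 101--166.

\bibitem{V02} D. Voiculescu, \emph{Cyclomorphy}, Int. Math. Res. Not. (2002),
no.~6, 299--332.

\bibitem{VDN} D. Voiculescu, K. Dykema, and A. Nica, \emph{Free Random
Variables}, CRM Monograph Series 1, Amer. Math. Soc., 1992.

\end{thebibliography}

\end{document}
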